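\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assu}[theo]{Assumption}
\newtheorem*{rema}{Remark}
\newtheorem*{nota}{Notation}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\Sp}{\mathbf S^2}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}

\title{Groups of surface diffeomorphisms of finite exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

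\begin{abstract}
We prove that every group of $C^2$ diffeomorphisms of the two-sphere, or of any closed connected surface, is finite as soon as it has finite exponent.
This settles the bounded Burnside problem for surface diffeomorphisms, with no assumption on an invariant area or on the parity of the exponent.
\end{abstract}

\tableofcontents

%
\section{Introduction}
%

\subsection*{Historical background}

We say that a group is \emph{periodic} if all its elements have finite order, and that it has \emph{exponent $n$} if all these orders divide $n$.
Burnside showed in 1905 that a subgroup of ${\rm GL}_d(\C)$ of finite exponent is finite \cite{Burnside}.
Abstract groups behave differently.
By the works of Novikov and Adian \cite{NA}, Ivanov \cite{Ivanov}, and Lysenok \cite{Lysenok}, every large integer is the exponent of an infinite finitely generated group.
Ghys and Farb asked on which side of this divide the transformation groups of compact manifolds stand, see Fisher's survey \cite{Fisher}.
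The question has a \emph{general} form, about finitely generated periodic groups, and a \emph{bounded} form, about groups of finite exponent.

On the circle both forms are easy.
Guelman and Liousse treated the compact orientable surfaces other than the sphere and the torus \cite{GL2}, as well as the torus in the presence of an invariant measure \cite{GL1}; see also Seo \cite{Seo}.
The sphere $\Sp$ has no homology or rotation vector to offer, and it has resisted.
Conejeros proved that a finitely generated group of homeomorphisms of $\Sp$ of finite exponent is finite if it is a $2$-group, or if it preserves the area and contains an element of even order \cite{Conejeros}.
Hurtado, Kocsard, and Rodr\'iguez Hertz solved the bounded problem for \emph{area-preserving} $C^\infty$ diffeomorphisms of $\Sp$ \cite{HKRH}.
Their article is the closest to the present one.

\paragraph{Main results.}
We solve the bounded problem for arbitrary $C^2$ diffeomorphisms of surfaces.

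\begin{theo}
\label{res: main}
	Let $M$ be a closed connected surface.
	Every subgroup of $\Diff^2(M)$ of finite exponent is finite.
\end{theo}

As in Burnside's theorem on linear groups, finite generation is not required.
For the sphere we get a complete list.

\begin{coro}
\label{res: sphere}
	Every subgroup of $\Diff^2(\Sp)$ of finite exponent is conjugate, by a $C^1$ diffeomorphism, to a finite subgroup of ${\rm O}(3)$.
\end{coro}

In particular any $C^2$ action of a free Burnside group on a closed surface factors through a finite group.

\begin{rema}
	Both the regularity and the bound on the orders are used in our proof.
	We make no claim about homeomorphisms, nor about periodic groups of infinite exponent.
\end{rema}

\subsection*{A probabilistic approach}

Let $G$ be a finitely generated subgroup of $\Diff^2(\Sp)$ of exponent $n$.
We show first that $G$ preserves a probability measure, and then that such a measure forces $G$ to be linear.

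\paragraph{A missing closing lemma.}
The argument of \cite{HKRH} starts from the following observation.
Consider the Lyapunov exponents $\lambda^- \leq \lambda^+$ of an ergodic process of compositions of the generators.
If neither vanishes, then Katok's closing lemma provides an element of $G$ with a hyperbolic fixed point, which cannot have finite order.
When $G$ preserves the area we have $\lambda^- + \lambda^+ = 0$, so both exponents are zero.
In general one is left with the possibility
\begin{equation*}
	\lambda^- < 0 = \lambda^+ ,
\end{equation*}
where the closing lemma does not apply.
If $G$ has no invariant measure, this is exactly what happens for the random walk.

\paragraph{Repeating a random word.}
In this situation we do not look for a periodic point.
Take two independent random words $a$ and $b$ of large length $t$.
At any given point, each of them contracts the area with overwhelming probability.
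It would be enough to find an orbit under $b, a, b, a, \dots$ along which $2n$ consecutive steps contract the area, since this contradicts $(ab)^n = 1$.
The difficulty is that, after two steps, the current point depends on the word about to be applied.
It might therefore always fall in the tiny region where this word expands.

We get around this by moving a whole finite set instead of a single point.
The place where this set lies is contained in a reference set, which depends only on the previous word.
Hence only an exponentially small proportion of the reference set is bad for the next word.
The point is then to keep the moving set almost as large as the reference set.
To prevent it from collapsing, we work near points at which no element of $G$ contracts all directions.
Such points exist because $G$ is periodic.
This conservation of the number of points can be seen as a finite-time relative of Ledrappier's invariance principle \cite{Ledrappier}.

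\paragraph{From a measure to a linear representation.}
The invariant measure $\nu$ obtained in this way may be singular, so \cite{HKRH} does not apply to it.
We regard $\nu$ as the curvature of a connection on the line bundle of degree $-3$ over $\Sp$.
The twisted $1$-forms orthogonal to the exact ones carry a Hermitian form with exactly two negative squares, on which $G$ acts projectively.
This is a non-atomic counterpart of the Hermitian forms that Deligne and Mostow \cite{DM} and Thurston \cite{Thurston} attach to weighted points on the sphere.
From the two negative directions we extract an embedding of $G$ in ${\rm PGL}_2(\C)$.

\subsection*{Outline of the paper}

Section~\ref{sec: dyn} gathers what we need from smooth and random dynamics.
The invariant measure is produced in Section~\ref{sec: measure}.
Section~\ref{sec: form}, which can be read independently of Section~\ref{sec: measure}, is devoted to the Hermitian form.
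We prove Theorem~\ref{res: main} in Section~\ref{sec: exponent}.

%
\section{Smooth dynamics}
%
\label{sec: dyn}

Throughout the article $M$ is a closed connected surface with a smooth Riemannian metric, and $d$ is the associated distance.
We write $\Jac g(x) = |\det Dg(x)|$.
The group $\Diff^2_0(M)$ consists of the diffeomorphisms joined to the identity by a $C^2$ isotopy.
It contains every orientation preserving element of $\Diff^2(M)$ if $M$ is the sphere, and every element acting trivially on $H_1(M,\Z)$ if $M$ is the torus \cite{Smale, EE}.

\subsection{General facts}

\paragraph{Finite groups.}
The next statement is classical.

\begin{lemm}
\label{res: finite groups}
	Assume that $M$ is oriented.
	A finite subgroup of $\Diff^2(M)$ is conjugate, by an orientation preserving $C^1$ diffeomorphism, to a group of holomorphic or anti-holomorphic automorphisms of a Riemann surface.
	If $M = \Sp$, it is conjugate in this way to a subgroup of ${\rm O}(3)$.
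\end{lemm}

\begin{proof}
	Averaging the metric gives an invariant metric of class $C^1$.
	It has isothermal coordinates of class $C^1$ \cite{Chern}.
	On the sphere we apply the uniformization theorem.
	A finite group of conformal transformations of $\Sp$ fixes a point of the hyperbolic $3$-space, hence is conjugate into ${\rm O}(3)$.
\end{proof}

\paragraph{Words.}
Fix a finite symmetric set $S \subset \Diff^2(M)$ with at least two elements, and let $G$ be the group it generates.
Given a word $a = (s_1, \dots, s_\ell) \in S^\ell$ and $0 \leq i \leq j \leq \ell$, we let
\begin{equation*}
	a_{i,j} = s_j \circ \dots \circ s_{i+1}.
\end{equation*}
We also write $a$ for the diffeomorphism $a_{0,\ell}$.
We say that $a$ is \emph{$K$-bounded at $x \in M$} if
\begin{equation*}
	\| Da_{i,j}(x_i) \| \leq K \quad \text{for all } 0 \leq i \leq j \leq \ell, \quad \text{where } x_i = a_{0,i}(x).
\end{equation*}
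This forces $K \geq 1$.
We read the word in the charts centered along the orbit of $x$:
\begin{equation*}
	F_{i,j} = \exp_{x_j}^{-1} \circ\, a_{i,j} \circ \exp_{x_i}.
\end{equation*}
Exponential maps are only used on balls of a fixed small radius, on which they are $2$-bi-Lipschitz.

\begin{lemm}[Distortion]
\label{res: distortion}
	There is $C \geq 1$, depending only on $M$ and $S$, with the following property.
	Let $a$ be a word of length $\ell \geq 1$ which is $K$-bounded at $x$.
	Let $\xi \in T_xM$ with $C\ell K^3 |\xi| \leq 1$, and set $y = \exp_x \xi$.
	Then $\xi_i = F_{0,i}(\xi)$ is defined for every $i$, and for all $i \leq j$,
	\begin{enumerate}
		\item $|\xi_i| \leq 2K|\xi|$;
		\item $\| DF_{i,j}(\xi_i) - Da_{i,j}(x_i)\| \leq C\ell K^3|\xi|$;
		\item $\Jac a_{0,j}(y) \leq 3 \Jac a_{0,j}(x)$.
	\end{enumerate}
\end{lemm}

\begin{proof}
	There are $r_0, C_0 > 0$ such that each map $F_{l-1,l}$ is defined on the ball of radius $r_0$ and has a $C_0$-Lipschitz derivative there.
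	We take $C \geq \max\{4C_0, 2/r_0\}$.
	Suppose that the first inequality holds for all indices less than $j$ and all $\xi$ in the ball of the statement.
	Then $DF_{i,j}(\xi_i)$ is a product of linear maps $Ds_l(x_{l-1}) + E_l$ with $\|E_l\| \leq 2C_0K|\xi|$.
	Expand this product.
	A term with $k$ factors $E_l$ contains $k+1$ strings of unperturbed factors, each of norm at most $K$.
	Therefore
	\begin{equation*}
		\| DF_{i,j}(\xi_i) - Da_{i,j}(x_i)\|
		\leq K\left[ \left(1 + 2C_0K^2|\xi|\right)^\ell - 1\right]
		\leq 4C_0 \ell K^3 |\xi|.
	\end{equation*}
	In particular $F_{0,j}$ is $2K$-Lipschitz on the ball, which gives the first inequality for the index $j$.
	The first two points follow by induction.
	The functions $\log \Jac s$, for $s \in S$, are Lipschitz.
	Hence the last point follows from the first one, once $C$ is large enough.
\end{proof}

\subsection{Random words}

A \emph{random word of length $\ell$} is a uniformly distributed element of $S^\ell$.
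Let $Y$ be a compact metrizable space on which $G$ acts by homeomorphisms.
A probability measure $\nu$ on $Y$ is \emph{stationary} if it is the average of the measures $s_*\nu$, for $s \in S$.
Stationary measures form a non-empty compact convex set.
Its extreme points are the \emph{ergodic} ones, i.e.\ those for which the skew product on $S^\N \times Y$ is ergodic.
An ergodic stationary measure $\nu$ on $M$ has two Lyapunov exponents $\lambda^-(\nu) \leq \lambda^+(\nu)$.
We refer to Kifer \cite{Kifer} for this material.

\paragraph{Lyapunov exponents.}
We use the next two theorems as black boxes.

\begin{theo}[Invariance principle \cite{Ledrappier, Crauel, AV}]
\label{res: invariance principle}
	Let $\nu$ be an ergodic stationary measure on $M$.
	If $\lambda^-(\nu) \geq 0$, then $\nu$ is $G$-invariant.
\end{theo}

\begin{theo}[Katok {\cite[Main Lemma]{Katok}}]
\label{res: katok}
	Let $F$ be a $C^2$ diffeomorphism of a closed manifold, preserving an ergodic probability measure with no zero Lyapunov exponent.
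	Then every neighborhood of the support of this measure contains a hyperbolic periodic orbit of $F$.
\end{theo}

The idea of applying the latter to periodic groups comes from \cite{HKRH}.

\begin{lemm}
\label{res: zero exponent}
	Assume that $G$ is a periodic subgroup of $\Diff^2_0(M)$.
	Then every ergodic stationary measure $\nu$ on $M$ has a zero Lyapunov exponent.
\end{lemm}

\begin{proof}
	Let $h$ be a smooth diffeomorphism of $\Sp$ with a horseshoe $\Sigma$ conjugate to the shift on $S^\Z$.
	We choose it so that the cylinders prescribing one letter lie in the interiors of pairwise disjoint closed discs $(D_s)_{s \in S}$.
	Using isotopies, we build a $C^2$ diffeomorphism
	\begin{equation*}
		F(y,x) = \left(h(y), f_y(x)\right)
	\end{equation*}
	of $\Sp \times M$ such that $f_y = s$ whenever $y \in D_s$.
	The natural extension of the skew product associated to $\nu$ is an ergodic $F$-invariant measure carried by $\Sigma \times M$.
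	Its exponents are $\lambda^\pm(\nu)$, together with two non-zero exponents coming from $h$.

	Suppose that none of them vanishes.
	By Theorem~\ref{res: katok}, $F$ has a hyperbolic periodic point $(y,x)$ whose orbit stays above the interiors of the discs.
	Near this point the return map is the product of a power of $h$ with some $g \in G$.
	Thus $g$ fixes $x$ and $Dg(x)$ has no eigenvalue of modulus one.
	This is impossible, as $g$ has finite order.
\end{proof}

\paragraph{Large deviations.}
A \emph{cocycle} on $Y$ is a continuous map $\sigma \colon G \times Y \to \R$ such that $\sigma(gh,y) = \sigma(g,hy) + \sigma(h,y)$.
Its \emph{mean} for a stationary measure $\nu$ is the average over $s \in S$ of $\int \sigma(s,y)\,d\nu(y)$.
The following estimate is standard, compare with Furstenberg and Kifer \cite{FK}.

\begin{lemm}
\label{res: large deviations}
	Let $\alpha \in \R$.
	Let $\sigma$ be a cocycle on $Y$ whose mean is less than $\alpha$ for every ergodic stationary measure.
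	There are $\theta, C_1 > 0$ such that for all $y \in Y$, $\ell \in \N$ and $R \geq 0$, a random word $a$ of length $\ell$ satisfies
	\begin{equation*}
		\Prob\left[\sigma(a,y) \geq \alpha \ell + R\right] \leq C_1e^{-\theta R}.
	\end{equation*}
\end{lemm}

\begin{proof}
	The mean is a continuous affine function of the measure, so its maximum is reached at an ergodic one.
	We claim that there is $k \geq 1$ such that random words of length $k$ satisfy $\Exp[\sigma(a,y)] < \alpha k$ for every $y \in Y$.
	Otherwise pick a counterexample $y_k$ for each $k$, and average the laws of $a_{0,i}(y_k)$ over $0 \leq i < k$.
	Any accumulation point of these measures is stationary with mean at least $\alpha$, a contradiction.

	By compactness the inequality of the claim is uniform in $y$, and $\sigma$ is bounded on words of length $k$.
	Hence for a small $\theta > 0$ we have $\Exp[e^{\theta(\sigma(a,y) - \alpha k)}] \leq 1$ for every $y$.
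	Cutting a word of length $\ell$ into independent blocks of length $k$ and a shorter one, we see that $\Exp[e^{\theta(\sigma(a,y) - \alpha \ell)}]$ is bounded independently of $y$ and $\ell$.
	We conclude with Markov's inequality.
\end{proof}

%
\section{Invariant measures}
%
\label{sec: measure}

This section is devoted to the proof of the following statement.

\begin{theo}
\label{res: invariant measure}
	Every finitely generated subgroup of $\Diff^2_0(M)$ of finite exponent preserves a Borel probability measure on $M$.
\end{theo}

\subsection{General setting}

We keep the notations of Section~\ref{sec: dyn} and argue by contradiction.

\begin{assu}
	The group $G$ is contained in $\Diff^2_0(M)$, has exponent $n$, and preserves no probability measure on $M$.
\end{assu}

According to Theorem~\ref{res: invariance principle} and Lemma~\ref{res: zero exponent}, \emph{every} ergodic stationary measure $\nu$ on $M$ satisfies
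\begin{equation}
\label{eqn: exponents}
	\lambda^-(\nu) < 0 = \lambda^+(\nu).
\end{equation}
The mean of the cocycle $\log \Jac$ for such a measure is $\lambda^-(\nu) + \lambda^+(\nu)$, which is negative.
Since the largest mean is reached at an ergodic measure, we can fix $\lambda > 0$ such that all these means are less than $-2\lambda$.

\paragraph{Points without contraction.}
For $x \in M$ we let
\begin{equation*}
	m(x) = \inf_{g \in G} \|Dg(x)\|.
\end{equation*}
The chain rule gives
\begin{equation}
\label{eqn: m}
	m(gx) \geq \frac{m(x)}{\|Dg(x)\|}, \quad \forall g \in G.
\end{equation}

\begin{lemm}
\label{res: rigid point}
	There is a point $o \in M$ with $m(o) = 1$.
\end{lemm}

\begin{proof}
	Clearly $m \leq 1$.
	Suppose that $m < 1$ everywhere.
	By compactness there are a small $r > 0$ and $\kappa < 1$ such that, for every $x \in M$, some element of $G$ is $\kappa$-Lipschitz on $B(x,r)$.
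	Applying such elements one after the other, we get a sequence $(x_i)$ with the following property: for all $i < j$, an element of $G$ maps $B(x_i,r)$ into $B(x_j, \kappa^{j-i}r)$.
	Choose $i < j$ such that $d(x_i,x_j) < r/4$ and $\kappa^{j-i} < 1/4$.
	The corresponding element sends $B(x_i,r)$ into its proper subset $B(x_i,r/2)$.
	Hence it has infinite order, a contradiction.
\end{proof}

\subsection{Good points}

\begin{nota}
	From now on $t$ is a large integer, $a$ and $b$ are words of length $t$, and
	\begin{equation*}
		\delta = e^{-\lambda t/2}.
	\end{equation*}
	All the parameters called $\epsilon$ or $\epsilon'$ lie in $(0, \lambda/10]$ and do not depend on $t$.
	In the expression ``for large $t$'', the threshold may depend on these parameters, but never on the words or on the points involved.
	A subset of $M$ is \emph{$\delta$-separated} if its distinct points are at distance at least $\delta$.
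\end{nota}

\begin{defi}
	The word $a$ is \emph{$\epsilon$-good at $x$} if it is $e^{\epsilon t}$-bounded at $x$ and $\Jac a(x) \leq e^{(\epsilon - 2\lambda)t}$.
	We let
	\begin{equation*}
		\cG_\epsilon(a) = \left\{ x \in M \;\middle|\; a \text{ is $\epsilon$-good at } x \text{ and } m(x) \geq e^{-\epsilon t} \right\}.
	\end{equation*}
	We write $N_\epsilon(a)$ for the largest cardinality of a $\delta$-separated subset of the image $a(\cG_\epsilon(a))$.
\end{defi}

Both $\cG_\epsilon(a)$ and $N_\epsilon(a)$ are non-decreasing in $\epsilon$.

\begin{lemm}
\label{res: good is likely}
	For every $\epsilon$ there is $c(\epsilon) > 0$ such that, for large $t$ and every $x \in M$, a random word of length $t$ fails to be $\epsilon$-good at $x$ with probability at most $e^{-c(\epsilon)t}$.
\end{lemm}

\begin{proof}
	The condition on the Jacobian is handled by Lemma~\ref{res: large deviations} with $\alpha = -2\lambda$ and $R = \epsilon t$.
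	Consider now the cocycle $\log |Dg(x)v|$ on the unit tangent bundle of $M$.
	An ergodic stationary measure on this bundle projects to an ergodic stationary measure $\nu$ on $M$.
	By Birkhoff's theorem and (\ref{eqn: exponents}), the mean of the cocycle is at most $\lambda^+(\nu) = 0$.
	So Lemma~\ref{res: large deviations} applies with $\alpha = \epsilon/2$.
	Fix $i < j$ and condition on the first $i$ letters.
	We use the lemma with $R = \epsilon t/4$ for both vectors of an orthonormal basis at $x_i$.
	It shows that the event $\|Da_{i,j}(x_i)\| > 2e^{3\epsilon t/4}$ has probability at most $2C_1e^{-\theta\epsilon t/4}$.
	There are at most $t^2$ pairs $(i,j)$, whence the result.
\end{proof}

\begin{lemm}
\label{res: good is open}
	For large $t$ the following holds.
	If $a$ is $\epsilon/2$-good at $x$ and $d(x,y) \leq \delta$, then $a$ is $\epsilon$-good at $y$.
\end{lemm}

\begin{proof}
	Let $K = e^{\epsilon t/2}$.
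	For large $t$ we have $CtK^3\delta \leq 1$.
	By Lemma~\ref{res: distortion}, the word $a$ is $8K$-bounded at $y$ and $\Jac a(y) \leq 3\Jac a(x)$.
\end{proof}

Near a good point, the map $a$ crushes the surface almost onto a curve.
The next lemma says that, if $m$ is not too small, a second good word cannot crush this curve any further.

\begin{lemm}[No collapse]
\label{res: no collapse}
	For large $t$ the following holds.
	Let $z \in \cG_\epsilon(a)$ be such that $b$ is $\epsilon$-good at $a(z)$.
	Let $x, x' \in M$ be at distance at most $e^{-9\epsilon t}$ from $z$.
	If $d(ax,ax') \geq \delta$, then $d(bax,bax') \geq e^{-4\epsilon t}\delta$.
\end{lemm}

\begin{proof}
	Set $\kappa = e^{-\epsilon t}$.
	The word of length $2t$ made of $a$ followed by $b$ is $\kappa^{-2}$-bounded at $z$.
	We read it in the charts along the orbit of $z$, and let $f = F_{0,t}$ and $h = F_{0,2t}$.
	We work on the ball $U \subset T_zM$ of radius $\kappa^8$.
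	There the error term in Lemma~\ref{res: distortion} is at most $2Ct\kappa^2 \leq \kappa/10$.
	Hence for every $\xi \in U$ we can write $Dh(\xi) = B(\xi)Df(\xi)$, with
	\begin{equation*}
		\|Df(\xi)\| \leq 2/\kappa, \quad
		\|B(\xi)\| \leq 2/\kappa, \quad
		|\det Df(\xi)| \leq e^{-\lambda t}, \quad
		\|Dh(\xi) - Dh(0)\| \leq \kappa/10.
	\end{equation*}
	Moreover $A = Dh(0) = D(ba)(z)$ satisfies $\|A\| \geq m(z) \geq \kappa$.

	Choose an orthonormal basis $(e_1,e_2)$ of $T_zM$ with $|Ae_1| = \|A\|$.
	Let $e = Ae_1/\|A\|$ and $\varphi = \langle h, e\rangle$.
	The gradient of $\varphi$ at the origin is $\|A\|e_1$.
	Consequently on $U$
	\begin{equation*}
		\partial_1 \varphi \geq 9\kappa/10 \quad \text{and} \quad |\partial_2\varphi| \leq \kappa/10.
	\end{equation*}
	So the level curves of $\varphi$ are graphs over the second coordinate, with slope at most $1/9$.
	Let $v$ be a unit vector tangent to such a curve at $\xi$, and $w$ a unit normal vector.
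	The linear form $\psi = \langle B(\xi)\,\cdot\,, e\rangle$ vanishes on $Df(\xi)v$, and has absolute value $|\operatorname{grad} \varphi(\xi)|$ on $Df(\xi)w$.
	Computing the area of the parallelogram spanned by these two vectors, we get
	\begin{equation}
	\label{eqn: along level}
		|Df(\xi)v| = \frac{|\det Df(\xi)| \, \|\psi\|}{|\operatorname{grad}\varphi(\xi)|} \leq 3\kappa^{-2}e^{-\lambda t}.
	\end{equation}

	Write $x = \exp_z\xi$ and $x' = \exp_z \xi'$.
	Follow the level curve of $\varphi$ from $\xi$ to the point $\xi''$ with the same second coordinate as $\xi'$, then the segment from $\xi''$ to $\xi'$.
	This path stays in the ball of radius $3\kappa^9$, hence in $U$.
	Its first part has length at most $1$.
	Its second part has length at most $10|h(\xi) - h(\xi')|/9\kappa$, because $\varphi(\xi'') = \varphi(\xi)$.
	Together with (\ref{eqn: along level}) this yields
	\begin{equation*}
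		|f(\xi) - f(\xi')| \leq 3\kappa^{-2}\left( e^{-\lambda t} + |h(\xi) - h(\xi')| \right).
	\end{equation*}
	Back in $M$ we obtain $d(bax,bax') \geq \kappa^3 d(ax,ax') - e^{-\lambda t}$.
	Since $\kappa^3\delta \geq e^{-4\lambda t/5}$, the conclusion follows.
\end{proof}

\subsection{Induction step}

The next proposition pushes a large separated set through one more word.
Note that the set $Y$ is allowed to depend on both words.

\begin{prop}
\label{res: induction step}
	For every $\epsilon'$ there is $\eta(\epsilon') > 0$ with the following property.
	Fix $\epsilon \leq \eta(\epsilon')$, and let $a, b$ be independent random words of length $t$.
	With probability tending to one as $t \to \infty$, the statement below holds.

	For every $\delta$-separated set $Y \subset a(\cG_\epsilon(a))$ with $|Y| \geq e^{-\eta(\epsilon') t}N_\epsilon(a)$, there is a $\delta$-separated set
	\begin{equation*}
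		Y' \subset b\left(Y \cap \cG_{\epsilon'}(b)\right)
		\quad \text{with} \quad
		|Y'| \geq e^{-30\epsilon' t}|Y|.
	\end{equation*}
\end{prop}

\begin{proof}
	Let $c = c(\epsilon'/2)$ be given by Lemma~\ref{res: good is likely}, and set $\eta = \eta(\epsilon') = \min\{c/4, \epsilon'/2\}$.
	In this proof $C'$ stands for a constant depending only on $M$.
	For each word $a$, fix a $\delta$-separated set $R(a) \subset a(\cG_\epsilon(a))$ with $N_\epsilon(a)$ elements.
	This set does not depend on $b$.
	By Markov's inequality, with probability at least $1 - e^{-ct/2}$, the word $b$ is $\epsilon'/2$-good at all points of $R(a)$ with at most $e^{-ct/2}N_\epsilon(a)$ exceptions.
	We assume that this is the case and that $t$ is large.

	Let $Y$ be as in the statement.
	Since $R(a)$ is maximal, every point of $Y$ is within $\delta$ of a point of $R(a)$.
	A ball of radius $\delta$ contains at most $C'$ points of $Y$.
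	By Lemma~\ref{res: good is open}, the number of points of $Y$ at which $b$ is not $\epsilon'$-good is at most
	\begin{equation*}
		C'e^{-ct/2}N_\epsilon(a) \leq C'e^{-ct/4}|Y| \leq |Y|/2.
	\end{equation*}
	On the other hand, (\ref{eqn: m}) shows that $m \geq e^{-2\epsilon t} \geq e^{-\epsilon' t}$ on $Y$.
	Hence $Y_1 = Y \cap \cG_{\epsilon'}(b)$ contains at least half of $Y$.

	The set $a^{-1}(Y_1)$ lies in $\cG_\epsilon(a) \subset \cG_{\epsilon'}(a)$.
	Cover $M$ by at most $C'e^{18\epsilon' t}$ sets of diameter at most $e^{-9\epsilon' t}$.
	Let $Z$ be the largest intersection of $a^{-1}(Y_1)$ with one of them.
	We apply Lemma~\ref{res: no collapse}, with the parameter $\epsilon'$, at any point of $Z$.
	It tells us that $ba(Z)$ is $e^{-4\epsilon' t}\delta$-separated.
	A ball of radius $\delta$ thus contains at most $C'e^{8\epsilon' t}$ of its points.
	Any maximal $\delta$-separated subset $Y'$ of $ba(Z)$ therefore satisfies
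	\begin{equation*}
		|Y'| \geq \frac{e^{-26\epsilon' t}}{2C'^2}|Y| \geq e^{-30\epsilon' t}|Y|. \qedhere
	\end{equation*}
\end{proof}

\subsection{Construction of an orbit}

\begin{proof}[Proof of Theorem~\ref{res: invariant measure}]
	We are going to apply Proposition~\ref{res: induction step} $L = 2n$ times.
	Each application increases $\epsilon$, so we first make sure that $N_\epsilon$ does not grow too much with $\epsilon$.

	\paragraph{Choice of the parameters.}
	For a random word $a$ of length $t$, let
	\begin{equation*}
		X_\epsilon(a) = \frac 1t \log \max\{1, N_\epsilon(a)\}.
	\end{equation*}
	A $\delta$-separated subset of $M$ has $O(\delta^{-2})$ points, so these random variables are uniformly bounded.
	By a diagonal argument we restrict $t$ to a subsequence along which $\Exp[X_\epsilon]$ converges to a limit $D(\epsilon)$, for every rational $\epsilon$.
	The function $D$ is non-negative and non-decreasing.
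	Let $D_0$ be its limit at zero.

	Pick any rational $\epsilon_L \in (0,\lambda/10]$.
	For $k = L-1, \dots, 0$ in this order, set $\eta_k = \eta(\epsilon_{k+1})$ and choose a rational $\epsilon_k > 0$ such that
	\begin{equation*}
		\epsilon_k \leq \min\left\{ \frac{\epsilon_{k+1}}2, \frac{\eta_k}{120} \right\}
		\quad \text{and} \quad
		D(\epsilon_k) - D_0 \leq \frac{\eta_k}{20L}.
	\end{equation*}
	In particular
	\begin{equation}
	\label{eqn: total loss}
		30(\epsilon_1 + \dots + \epsilon_k) \leq \eta_k/2, \quad \forall k < L.
	\end{equation}

	\paragraph{Choice of the words.}
	For $k < L$ and large $t$, the non-negative random variable $X_{\epsilon_k} - X_{\epsilon_0}$ has expectation at most $\eta_k/10L$.
	So it exceeds $\eta_k/2$ with probability at most $1/5L$.
	Moreover, with probability tending to one, $\cG_{\epsilon_0}(a)$ contains the point $o$ of Lemma~\ref{res: rigid point}.
	Consequently two independent random words $a$ and $b$ have all the following properties with probability at least $3/5 - o(1)$.
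	\begin{enumerate}
		\item Both $N_{\epsilon_0}(a)$ and $N_{\epsilon_0}(b)$ are positive.
		\item For all $k < L$ and $w \in \{a,b\}$, we have $N_{\epsilon_k}(w) \leq e^{\eta_k t/2}N_{\epsilon_0}(w)$.
		\item For all $k < L$, the statement of Proposition~\ref{res: induction step} with $(\epsilon,\epsilon') = (\epsilon_k, \epsilon_{k+1})$ holds for $(a,b)$ and for $(b,a)$.
	\end{enumerate}
	Fix such $t$, $a$ and $b$.
	The conditions are symmetric, so we may assume that $N = N_{\epsilon_0}(a)$ is at least $N_{\epsilon_0}(b)$.
	Let $w_k = a$ if $k$ is even, and $w_k = b$ if $k$ is odd.

	\paragraph{The induction.}
	We build $\delta$-separated sets $Y_0, \dots, Y_L$ such that
	\begin{equation*}
		Y_k \subset w_k\left(\cG_{\epsilon_k}(w_k)\right)
		\quad \text{and} \quad
		|Y_k| \geq e^{-30(\epsilon_1 + \dots + \epsilon_k)t}N.
	\end{equation*}
	The set $Y_0$ is given by the definition of $N$.
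	Suppose that $Y_k$ is defined for some $k < L$.
	By (\ref{eqn: total loss}) and the second property above,
	\begin{equation*}
		|Y_k| \geq e^{-\eta_kt/2}N_{\epsilon_0}(w_k) \geq e^{-\eta_kt}N_{\epsilon_k}(w_k).
	\end{equation*}
	The third property then provides a suitable set
	\begin{equation*}
		Y_{k+1} \subset w_{k+1}\left(Y_k \cap \cG_{\epsilon_{k+1}}(w_{k+1})\right).
	\end{equation*}

	\paragraph{Conclusion.}
	The set $Y_L$ is not empty.
	Going backward from one of its points, we find $y_0, \dots, y_L$ such that $y_k = w_k(y_{k-1})$ and $w_k$ is $\epsilon_k$-good at $y_{k-1}$, for every $k \geq 1$.
	In particular $\Jac w_k(y_{k-1}) < 1$.
	Hence the Jacobian at $y_0$ of
	\begin{equation*}
		w_L \circ \dots \circ w_1 = (ab)^n
	\end{equation*}
	is less than one.
	However this map is the identity, and we have reached a contradiction.
\end{proof}

%
\section{The Hermitian form of a measure}
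%
\label{sec: form}

We now turn to the second half of the proof.

\begin{theo}
\label{res: linear}
	Let $G$ be a countable group of orientation preserving $C^2$ diffeomorphisms of $\Sp$, of finite exponent.
	If $G$ preserves a Borel probability measure without atoms, then $G$ embeds in ${\rm PGL}_2(\C)$.
\end{theo}

\subsection{Pontryagin spaces}

\paragraph{Definitions.}
A \emph{Pontryagin space of index $\kappa \in \N$} is a complex Hilbert space $\Pi = \Pi_- \oplus \Pi_+$, with $\dim \Pi_- = \kappa$, endowed with the Hermitian form
\begin{equation*}
	Q(x,x) = \|x_+\|^2 - \|x_-\|^2.
\end{equation*}
Orthogonality and isometries always refer to $Q$.
Isometries are assumed to be bijective.
They are bounded operators, and $\|\gamma^{-1}\| = \|\gamma\|$.
A subspace is \emph{isotropic} if $Q$ vanishes identically on it, in which case its dimension is at most $\kappa$.
We need two standard facts \cite[Chapter~IX]{Bognar}.
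\begin{itemize}
	\item If $V$ is a closed subspace with $V \cap V^\perp = 0$, then $\Pi = V \oplus V^\perp$. Both summands are Pontryagin spaces, and their indices add up to $\kappa$.
	\item If $I$ is isotropic, then $I^\perp/I$ is a Pontryagin space of index $\kappa - \dim I$.
\end{itemize}

Let $\gamma$ be an isometry, some positive power of which is a scalar.
Then $\Pi$ is the orthogonal sum of the finitely many eigenspaces of $\gamma$.
The \emph{negative spectrum} of $\gamma$ is the list of $\kappa$ complex numbers in which each eigenvalue is repeated according to the index of its eigenspace.
Equivalently, it is the spectrum of $\gamma$ on any invariant negative definite subspace of dimension $\kappa$.

\paragraph{Groups of isometries.}
For bounded groups we rely on the following result.

\begin{theo}[Ostrovskii-Shulman-Turowska \cite{OST}]
\label{res: ost}
	A uniformly bounded group of isometries of a separable Pontryagin space preserves an equivalent Hilbert norm.
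\end{theo}

Unbounded groups are handled by rescaling, a familiar device in the study of operator semigroups \cite{RR}.

\begin{prop}
\label{res: negative spectrum}
	Let $\Gamma$ be a countable group acting by isometries on a separable Pontryagin space $\Pi$ of index $\kappa$.
	Assume that there is $n \geq 1$ such that $\gamma^n$ acts as a scalar, for every $\gamma \in \Gamma$.
	Then there is a representation $\rho \colon \Gamma \to {\rm GL}_\kappa(\C)$ with the following properties.
	\begin{enumerate}
		\item For every $\gamma \in \Gamma$, the spectrum of $\rho(\gamma)$ is the negative spectrum of $\gamma$.
		\item If $\gamma$ acts on $\Pi$ as a scalar, then $\rho(\gamma)$ is the same scalar.
	\end{enumerate}
\end{prop}

\begin{proof}
	We proceed by induction on $\kappa$, the case $\kappa = 0$ being empty.
	Suppose first that $\Gamma$ is uniformly bounded.
	With respect to the norm of Theorem~\ref{res: ost}, the form $Q$ is represented by an invertible self-adjoint operator commuting with $\Gamma$.
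	Its negative spectral subspace is invariant, negative definite, and of dimension $\kappa$.
	We take for $\rho$ the action on this subspace.

	Suppose now that $\|\gamma_j\| \to \infty$ for a sequence $(\gamma_j)$ in $\Gamma$.
	The ultrapower of the Hilbert space $\Pi$ along a non-principal ultrafilter $\omega$ is $\Pi_\omega = \Pi_- \oplus (\Pi_+)_\omega$.
	It is a Pontryagin space of index $\kappa$ containing $\Pi$.
	The group $\Gamma$ acts on it, with the same scalars and the same negative spectra.
	The sequences $\gamma_j/\|\gamma_j\|$ and $\gamma_j^{-1}/\|\gamma_j\|$ define two operators $T$ and $T'$ of norm one on $\Pi_\omega$, which are adjoint for $Q$.
	Their respective images $R$ and $R'$ are non-zero and isotropic, hence finite dimensional.
	Moreover $\ker T = R'^\perp$.

	Let $\alpha_1, \dots, \alpha_k \in \Gamma$.
	For every $j$, the operator $(\gamma_j\alpha_1 \cdots \gamma_j\alpha_k)^n$ is a scalar of modulus one.
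	Dividing by $\|\gamma_j\|^{kn}$, we get
	\begin{equation*}
		(T\alpha_1 \cdots T\alpha_k)^n = 0.
	\end{equation*}
	Thus the operators $T\gamma$, for $\gamma \in \Gamma$, generate a semigroup of nilpotent endomorphisms of $R$.
	By Levitzki's theorem such a semigroup is triangularizable \cite[Chapter~2]{RR}, so it kills a non-zero vector $\xi \in R$.
	In other words, $\Gamma\xi$ is orthogonal to $R'$.

	Let $\Pi'$ be the closed span of $\Pi$, $\Gamma R$, and $\Gamma R'$.
	It is separable, invariant, and contains $\Pi_-$.
	Hence it is a Pontryagin space of index $\kappa$, and from now on we work in $\Pi'$.
	Let $V$ be the closed span of $\Gamma\xi$, and $I = V \cap V^\perp$.
	We distinguish two cases.
	\begin{itemize}
		\item \emph{Assume that $I \neq 0$.}
		The induction hypothesis provides a representation $\rho'$ associated to $I^\perp/I$.
		Let $\rho$ be the sum of $\rho'$ and of the action on $I$.
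		Given $\gamma \in \Gamma$, the subspaces $I$ and $I^\perp$ split along the eigenspaces of $\gamma$.
		Applying the second fact above in each eigenspace, we see that $\rho(\gamma)$ has the required spectrum.
		\item \emph{Assume that $I = 0$.}
		Then $\Pi' = V \oplus V^\perp$.
		The first summand contains $\xi$ and the second one contains $R'$, so neither is positive definite.
		Hence both have index less than $\kappa$.
		We take the sum of the two representations given by the induction hypothesis.
	\end{itemize}
	In all cases scalars act as claimed.
\end{proof}

\subsection{Connections with prescribed curvature}

We identify $\Sp$ with the complex projective line.
Let $\omega$ be the round area form of total mass one, and $K$ the canonical bundle.
Let $L = \mathcal O(-3)$, with its ${\rm SU}(2)$-invariant Hermitian metric.
Its Chern connection $\nabla_0$ has curvature $6\pi i\omega$.
In this section $\nu$ is a Borel probability measure on $\Sp$ without atoms.

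\paragraph{Function spaces.}
We write $\cW$ for the space of functions that belong to the Sobolev space $W^{1,p}$ for every $p \in (1,2)$.
The space $\cW(L)$ of sections of $L$ is defined in the same way.
Their elements lie in $L^q$ for every finite $q$.
By H\"older's inequality, $\cW$ is an algebra, $\cW(L)$ is a module over it, and the Leibniz rule holds.

Let $\cH = \cH^{1,0} \oplus \cH^{0,1}$ be the space of square integrable $1$-forms with values in $L$.
It carries the Hermitian form
\begin{equation*}
	Q(\alpha,\beta) = i\int_{\Sp} \alpha \wedge \bar\beta,
\end{equation*}
where the coefficients are paired using the metric of $L$.
This form does not involve the complex structure of the sphere.
We normalize the norm of $\cH$ so that $Q(\alpha,\alpha) = \|\alpha^{1,0}\|^2 - \|\alpha^{0,1}\|^2$.

\paragraph{The potential.}
Let $d$ be the chordal distance on $\Sp$, scaled to have diameter one.
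Set
\begin{equation*}
	u(x) = -3\int \log d(x,y)\, d\nu(y).
\end{equation*}
Then $u \geq 0$, $u \in \cW$, and $\partial\bar\partial u = 3\pi i(\nu - \omega)$ as distributions.
The next observation is classical, see for instance \cite{BM}.

\begin{lemm}
	The function $e^u$ belongs to $L^q$ for every finite $q$.
	Consequently $e^{\pm u} \in \cW$.
\end{lemm}

\begin{proof}
	As $\nu$ has no atom, every point has a neighborhood $U$ with $3q\nu(U) \leq 1$.
	Near this point, the complement of $U$ contributes a bounded amount to $u$.
	If $\nu(U) > 0$, Jensen's inequality gives
	\begin{equation*}
		\exp\left(-3q\int_U \log d(x,y)\,d\nu(y)\right) \leq \frac 1{\nu(U)}\int_U \frac{d\nu(y)}{d(x,y)}.
	\end{equation*}
	The right hand side is an integrable function of $x$.
\end{proof}

We consider the unitary connection
\begin{equation*}
	\nabla = \nabla_\nu = \nabla_0 + \bar\partial u - \partial u.
\end{equation*}
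Its coefficients are in $L^p$ for every $p < 2$, and its curvature is $6\pi i\omega + 2\partial\bar\partial u = 6\pi i\nu$.
For $f \in \cW(L)$ we have
\begin{equation}
\label{eqn: dbar}
	\nabla^{0,1}f = e^{-u}\bar\partial(e^uf).
\end{equation}

\paragraph{Exact forms.}
We let
\begin{equation*}
	E = \cH \cap \left\{\nabla f \mid f \in \cW(L)\right\}.
\end{equation*}
The space $H^0(K \otimes L^{-1}) = H^0(\mathcal O(1))$ has dimension two.
Hence
\begin{equation*}
	\cH_0 = \left\{ \beta \in \cH^{0,1} \;\middle|\; \int e^u\,\sigma \wedge \beta = 0, \ \forall \sigma \in H^0(K \otimes L^{-1}) \right\}
\end{equation*}
is a closed subspace of codimension two in $\cH^{0,1}$.
The computation behind the next lemma is the one of Aharonov and Casher \cite{AC}, which was extended to measures by Erd\H os and Vougalter \cite{EV}.

\begin{lemm}
\label{res: graph}
	The space $E$ is the graph of a linear map $\cH_0 \to \cH^{1,0}$ of norm at most one.
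	In particular $E$ is closed and $Q$ is non-positive on $E$.
\end{lemm}

\begin{proof}
	Let $p \in (1,2)$.
	The operator $\bar\partial$, from $W^{1,p}$ sections of $L$ to $L^p$ forms of type $(0,1)$, is injective since $L$ has negative degree.
	By Serre duality and elliptic regularity, it is an isomorphism onto the annihilator of $H^0(K \otimes L^{-1})$.
	In view of (\ref{eqn: dbar}), given $\beta \in \cH^{0,1}$, the equation $\nabla^{0,1}f = \beta$ has a solution $f \in \cW(L)$ if and only if $\beta \in \cH_0$.
	This solution is then unique, namely $f = e^{-u}\bar\partial^{-1}(e^u\beta)$.
	It remains to prove that $\nabla^{1,0}f$ is square integrable, with norm at most $\|\beta\|$.

	Convolve $\nu$ and $u$ with a smooth approximate identity of ${\rm SO}(3)$.
	We get smooth probability measures $\nu_j$, with potentials $u_j$ and connections $\nabla_j$.
	The functions $u_j$ are non-negative and converge to $u$ in $W^{1,p}$ for every $p < 2$.
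	By Jensen's inequality $(e^{u_j})$ is bounded in every $L^q$.
	Hence $e^{\pm u_j}$ converges to $e^{\pm u}$ in every $L^q$ with $q$ finite.

	Choose smooth forms $\beta_j$ converging to $\beta$ in $\cH^{0,1}$.
	After a correction tending to zero, taken in a fixed plane of smooth forms, we may assume that $e^{u_j}\beta_j$ annihilates $H^0(K \otimes L^{-1})$.
	The smooth sections $f_j = e^{-u_j}\bar\partial^{-1}(e^{u_j}\beta_j)$ converge to $f$ in every $L^q$.
	Therefore $\nabla_jf_j$ converges to $\nabla f$ as distributions.
	Since $\nabla_j$ has curvature $6\pi i\nu_j$, Stokes' formula gives
	\begin{equation*}
		\|\nabla_j^{1,0}f_j\|^2 - \|\beta_j\|^2 = Q(\nabla_jf_j, \nabla_jf_j) = -6\pi\int |f_j|^2\,d\nu_j \leq 0.
	\end{equation*}
	The result follows by weak compactness in $\cH^{1,0}$.
\end{proof}

\paragraph{The space $\Pi(\nu)$.}
Let $E^\perp$ be the orthogonal of $E$ for $Q$.
As $E$ is closed we have $E^{\perp\perp} = E$.
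So $Q$ induces a non-degenerate form on
\begin{equation*}
	W = E^\perp/(E \cap E^\perp).
\end{equation*}
Let $N$ be the orthogonal complement of $\cH_0$ in $\cH^{0,1}$.
It is a negative definite plane contained in $E^\perp$.
No negative definite subspace $N'$ of $E^\perp$ has larger dimension.
Indeed $Q$ is non-positive on the direct sum $E \oplus N'$, so this sum projects injectively to $\cH^{0,1}$, where the image of $E$ already has codimension two.
It follows that $W = N \oplus W_+$, where $W_+$ is orthogonal to $N$ and positive definite.
Completing $W_+$, we obtain a separable Pontryagin space $\Pi(\nu)$ of index two.

If $(e_1,e_2)$ is an orthonormal basis of $N$, the norm of $\Pi(\nu)$ is given by
\begin{equation*}
	\|x\|^2 = Q(x,x) + 2|Q(x,e_1)|^2 + 2|Q(x,e_2)|^2.
\end{equation*}
This formula shows that any linear bijection preserving $Q$ between two spaces such as $W$ is bounded.
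Hence it extends to an isometry between their completions.

\subsection{The action of diffeomorphisms}

\paragraph{Lifts.}
We lift diffeomorphisms to $L$ as in Kostant's prequantization \cite{Kostant}.
Let $g$ be an orientation preserving $C^1$ diffeomorphism of $\Sp$, and $\nu' = g_*\nu$.
A \emph{lift} of $g$ is a bundle map $\gamma$ of $L$ covering $g$ with the following properties.
\begin{enumerate}
	\item It is the product of a unitary $C^1$ bundle map and of the multiplication by $e^{i\varphi}$, for some real function $\varphi \in \cW$.
	\item It sends $\nabla_\nu$ to $\nabla_{\nu'}$.
\end{enumerate}
Lifts can be composed and inverted.

\begin{lemm}
\label{res: lifts}
	The diffeomorphism $g$ has a lift, which is unique up to a constant of modulus one.
	Every lift induces an isometry from $\Pi(\nu)$ onto $\Pi(\nu')$, compatibly with composition.
\end{lemm}

\begin{proof}
	Since $g$ has degree one, it is covered by a unitary $C^1$ bundle map $\gamma_0$.
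	In local unitary trivializations, the pull-back by $\gamma_0$ of a connection $d + iA$ is $d + i(g^*A + d\psi)$, where $\psi$ is of class $C^1$.
	If $A$ is integrable and $dA$ is a measure, then $d(g^*A) = g^*(dA)$, because the identity defining $dA$ can be tested against $C^1$ functions.
	Thus $\gamma_0^*\nabla_{\nu'}$ and $\nabla_\nu$ have the same curvature.
	Their difference is $i$ times a closed real $1$-form, which lies in $L^p$ for every $p < 2$.
	On the sphere, such a form is the differential of a real function $\varphi \in \cW$.
	Multiplying $\gamma_0$ by $e^{-i\varphi}$ produces a lift.
	Two lifts differ by a function of modulus one whose differential is zero, i.e.\ by a constant.

	A lift preserves $\cW(L)$.
	It acts on $\cH$ as a bounded invertible operator, which preserves $Q$ by the change of variables formula.
	It intertwines the connections, so it sends the space $E$ of $\nu$ onto that of $\nu'$.
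	Hence it induces an isometry between the spaces $W$, and then between their completions.
\end{proof}

\begin{lemm}
\label{res: two eigenvalues}
	Let $g \neq 1$ be an orientation preserving $C^2$ diffeomorphism of finite order such that $g_*\nu = \nu$.
	The negative spectrum on $\Pi(\nu)$ of any lift of $g$ consists of two distinct numbers.
\end{lemm}

\begin{proof}
	Some power of the lift is a scalar, so the statement makes sense.
	It does not depend on the chosen lift.
	By Lemmas~\ref{res: finite groups} and \ref{res: lifts}, after conjugating $g$ and replacing $\nu$ by its image, we may assume that $g$ is a rotation of angle $\theta \notin 2\pi\Z$.
	Then $u$ is $g$-invariant.
	Hence a pre-image of $g$ in ${\rm SU}(2)$, acting on $L$ in the natural way, is a lift of $g$.
	This lift preserves $\cH^{0,1}$ and $\cH_0$, and thus $N$.
	The plane $N \simeq \cH^{0,1}/\cH_0$ is equivariantly dual to $H^0(\mathcal O(1))$.
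	So the eigenvalues on $N$ are, up to a common sign, $e^{i\theta/2}$ and $e^{-i\theta/2}$.
	They are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res: linear}]
	Let $\nu$ be the invariant measure and $n$ the exponent of $G$.
	Choose a lift of each element of $G$, and let $\Gamma$ be the countable group they generate.
	By Lemma~\ref{res: lifts}, this group acts by isometries on $\Pi(\nu)$, and the kernel of $\Gamma \to G$ consists of scalars.
	In particular $\gamma^n$ is a scalar for every $\gamma \in \Gamma$.
	The representation given by Proposition~\ref{res: negative spectrum} descends to a homomorphism $G \to {\rm PGL}_2(\C)$.
	According to Lemma~\ref{res: two eigenvalues}, a non-trivial element of $G$ is sent to the class of a matrix with two distinct eigenvalues.
	So this homomorphism is one-to-one.
\end{proof}

%
\section{Groups of finite exponent}
%
\label{sec: exponent}

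We can now assemble the two halves.
Below, \emph{Burnside's theorem} refers to the finiteness of subgroups of ${\rm GL}_d(\C)$ of finite exponent \cite{Burnside}.

\subsection{The sphere}

\begin{prop}
\label{res: sphere fg}
	Every finitely generated group $G$ of orientation preserving $C^2$ diffeomorphisms of $\Sp$ of finite exponent is finite.
\end{prop}

\begin{proof}
	By Theorem~\ref{res: invariant measure}, $G$ preserves a probability measure $\nu$.
	Assume first that $\nu$ has no atom.
	Then $G$ embeds in ${\rm PGL}_2(\C)$ by Theorem~\ref{res: linear}, hence in ${\rm GL}_3(\C)$.
	So $G$ is finite by Burnside's theorem.

	Assume now that $\nu$ has an atom $x$.
	The orbit of $x$ is finite, so its stabilizer $G_x$ has finite index in $G$.
	Each element of $G_x$ is $C^1$ conjugate to a rotation (Lemma~\ref{res: finite groups}).
	Hence it is trivial as soon as its derivative at $x$ is.
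	Thus $G_x$ embeds in ${\rm GL}(T_x\Sp)$, and Burnside's theorem applies again.
\end{proof}

\subsection{Other surfaces}

\begin{proof}[Proof of Theorem~\ref{res: main} and Corollary~\ref{res: sphere}]
	Let $G$ be a subgroup of $\Diff^2(M)$ of exponent $n$.
	If $M$ is not orientable, every element of $G$ has a unique orientation preserving lift to the orientation cover, and these lifts form a copy of $G$.
	If $M$ is orientable, we pass to a subgroup of index at most two.
	So we may assume that $M$ is oriented, of genus $k$, and that $G$ preserves the orientation.

	\paragraph{Finitely generated subgroups.}
	Let $H$ be a finitely generated subgroup of $G$.
	We claim that $H$ is finite.
	For $k = 0$ this is Proposition~\ref{res: sphere fg}.
	For $k \geq 1$, the kernel $H_0$ of the action of $H$ on $H_1(M,\Z)$ has finite index, by Burnside's theorem.
	If $k \geq 2$, then $H_0$ is trivial.
	Indeed its elements are conjugate to automorphisms of Riemann surfaces, and in genus at least two such automorphisms are determined by their action on homology.
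	If $k = 1$, then $H_0$ is a finitely generated subgroup of $\Diff^2_0(M)$.
	By Theorem~\ref{res: invariant measure} it preserves a probability measure.
	Guelman and Liousse proved that a finitely generated periodic group of homeomorphisms of the torus preserving a probability measure is finite \cite{GL1}.
	This completes the proof of the claim.

	\paragraph{A uniform bound.}
	By Lemma~\ref{res: finite groups}, $H$ is a finite group of automorphisms of a Riemann surface of genus $k$, and it has exponent $n$.
	Its order is therefore at most $\max\{2n, 60\}$ if $k = 0$, at most $6n^2$ if $k = 1$, and at most $84(k-1)$ if $k \geq 2$.
	This bound does not depend on $H$.
	Consequently $G$ itself is finite, which proves Theorem~\ref{res: main}.
	Corollary~\ref{res: sphere} now follows from Lemma~\ref{res: finite groups}.
\end{proof}

\end{document}
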